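\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cal}{Cal}

\begin{document}
\title{The sharp energy-capacity inequality on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the $\pi_1$-sensitive Hofer--Zehnder capacity is bounded by the displacement energy, with the optimal constant $1$, in every tame, strongly semipositive symplectic manifold. We then show that some hypothesis at infinity is unavoidable: in each dimension $2n\geq 4$ we construct an exact symplectic manifold containing a copy of the standard $\R^{2n}$ with zero displacement energy. Hofer's pseudo-norm vanishes identically on this manifold, and also on the symplectization of every overtwisted contact manifold of dimension at least five. These examples contradict the energy-capacity inequality and the Non-Squeezing Theorem of Lalonde and McDuff as stated for arbitrary noncompact manifolds.
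\end{abstract}
\maketitle

\section{Introduction}

Throughout the paper, manifolds are connected, Hausdorff, second countable and without boundary. Given a symplectic manifold $(M,\omega)$ and a compactly supported smooth function $H\colon[0,1]\times M\to\R$, we write $H_t=H(t,\cdot)$ and denote by $\phi_H^t$ the flow of the vector field determined by $\iota_{X_{H_t}}\omega=dH_t$. The maps $\phi_H^1$ make up the group $\Ham^c(M)$. The \emph{length} of the path $\{\phi_H^t\}_{0\leq t\leq1}$ and the \emph{Hofer pseudo-norm} of $\phi\in\Ham^c(M)$ are
\[ L(H)=\int_0^1\Big(\max_M H_t-\min_M H_t\Big)dt,\qquad \|\phi\|=\inf\{L(H)\mid \phi_H^1=\phi\}. \]
For compact $A\subset M$, the \emph{displacement energy} $e(A,M)$ is the infimum of $\|\phi\|$ over those $\phi$ with $\phi(A)\cap A=\varnothing$. For general $A$ one takes the supremum over the compact subsets of $A$.

Call a compactly supported function $H\colon M\to\R$ \emph{slow} if all contractible periodic orbits of $X_H$ of period at most $1$ are constant. Let $\mathcal H(A)$ consist of the smooth functions $H\geq0$ with compact support in $A$ which take each of the values $0$ and $\max H$ on a nonempty open set. The \emph{$\pi_1$-sensitive Hofer--Zehnder capacity} is
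\[ c_{HZ}^\circ(A,M)=\sup\{\max H\mid H\in\mathcal H(A)\text{ is slow}\}. \]
Forbidding noncontractible orbits of period at most $1$ as well gives the Hofer--Zehnder capacity $c_{HZ}(A)$. The Gromov width $w_G(A)$ is the supremum of $\pi r^2$ over the radii $r$ of balls $B^{2n}(r)$ that embed symplectically in $A$, where $2n=\dim M$. One has $w_G(A)\leq c_{HZ}(A)\leq c_{HZ}^\circ(A,M)$; see \cite{HZ}.

Usher \cite{U} proved the \emph{sharp energy-capacity inequality}
\begin{equation}\label{sharp} c_{HZ}^\circ(A,M)\leq e(A,M)\qquad\text{for all }A\subset M \end{equation}
for closed $M$, and raised the question of extending it to noncompact manifolds, in particular to tame ones. Recall that $(M,\omega)$ is \emph{tame} if it has an almost complex structure $J$ and a complete metric, with sectional curvature bounded above and injectivity radius bounded away from zero, such that $\omega(X,JX)\geq C_1|X|^2$ and $|\omega(X,Y)|\leq C_2|X||Y|$ for some $C_1,C_2>0$. It is \emph{strongly semipositive} if no class $B\in\pi_2(M)$ has $\omega(B)>0$ and $2-n\leq c_1(B)<0$. Our two main results are as follows.

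\begin{theorem}\label{tame} The inequality \eqref{sharp} holds in every tame, strongly semipositive symplectic manifold.
\end{theorem}

\begin{theorem}\label{wild} For each $n\geq2$ there is an exact symplectic $2n$-manifold $(M,\omega)$ with an open subset $A$, symplectomorphic to the standard $\R^{2n}$, such that $e(A,M)=0$. Thus
\[ w_G(A)=c_{HZ}(A)=c_{HZ}^\circ(A,M)=\infty\quad\text{while}\quad e(A,M)=0. \]
Moreover, $\|\phi\|=0$ for every $\phi\in\Ham^c(M)$.
\end{theorem}

The constant in Theorem \ref{tame} is optimal, since small Darboux balls give equality. The theorem covers all tame $4$-manifolds, all twisted cotangent bundles of closed manifolds, and all covers of closed strongly semipositive manifolds. Such manifolds need not be convex at infinity.

Among noncompact manifolds, \eqref{sharp} was known for $\R^{2n}$ \cite{HZ}, for aspherical convex manifolds \cite{FGS}, for all convex manifolds by work of Sugimoto \cite{Su}, and for the manifolds of Type (C$^\circ$) of \cite{U}. The last class includes those exhausted by compact domains that embed symplectically and $\pi_1$-injectively in closed manifolds of the same dimension. In the setting of Theorem \ref{tame}, Schlenk \cite{Sch} proved $c_{HZ}^\circ\leq4e$. We use the same analytic input as he does, namely Theorem \ref{minimal} below, and our contribution is the passage from $4$ to $1$. Semipositivity is needed only in order to quote that theorem. We do not undertake the virtual cycle constructions that its removal would require.

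Theorem \ref{wild} rules out the possibility, mentioned in \cite[Section 2.3.3]{CHLS}, that $c_{HZ}\leq e$ holds on all symplectic manifolds, and no larger constant repairs the inequality. The phenomenon also occurs on familiar manifolds.

\begin{theorem}\label{ot} Let $(Y,\ker\alpha)$ be a contact manifold of dimension at least $5$ which is overtwisted in the sense of \cite{BEM}. Then the Hofer pseudo-norm of the symplectization $SY=((0,\infty)\times Y,d(r\alpha))$ vanishes identically. In particular, for each $m\geq3$ there is a symplectic form on $\R^{2m}$ whose Hofer pseudo-norm vanishes identically.
\end{theorem}

The closest precedents that we know concern submanifolds rather than open sets. Muller \cite{Mul} and Murphy \cite{Mur} found displaceable closed exact Lagrangians in manifolds of dimension at least six that are not tame. Del Pino and Nakamura \cite{dPN} give open overtwisted contact manifolds in which the Legendrian analogue of Hofer's distance vanishes.

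\begin{remark}\label{conflict} Theorem 1.1 and Corollary 1.2 of Lalonde and McDuff's paper \cite{LM} assert that $w_G\leq2e$, and that Hofer's pseudo-norm is nondegenerate, on \emph{every} symplectic manifold. Theorem \ref{wild} contradicts these statements in that generality, and Corollary \ref{squeeze} below likewise contradicts \cite[Theorem 1.4]{LM}. This is not a matter of conventions, since our displacing Hamiltonians are compactly supported and uniformly small. We have not isolated the step of the argument in \cite{LM} that fails. However, the construction of $M$ and the proof that $e(A,M)=0$ are explicit and elementary, and use no result from the literature. For closed manifolds, and for those in Theorem \ref{tame}, the inequality $w_G\leq2e$ and nondegeneracy remain true, as they follow from \eqref{sharp}.
\end{remark}

The restriction on the dimension in Theorem \ref{wild} is necessary:

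\begin{cor} The inequality \eqref{sharp} holds for all symplectic manifolds of dimension $2n\geq 2$ if and only if $n=1$.
\end{cor}

\begin{proof} Only the case $n=1$ remains. Exhaust an open surface by compact subsurfaces. Attaching a one-holed torus to each boundary circle of such a subsurface, and extending the area form, embeds it $\pi_1$-injectively in a closed surface. So every surface is of Type (C$^\circ$), and \cite{U} applies.
\end{proof}

\subsection{A consequence for symplectic embeddings}

The wrapping construction of \cite[Section 4]{LM} turns Theorem \ref{wild} into a squeezing result.

\begin{cor}\label{squeeze} Let $M$ be as in Theorem \ref{wild}. For all $R,\ep>0$, the ball $B^{2n+2}(R)$ embeds symplectically in $M\times B^2(\ep)$.
\end{cor}

\begin{proof} Put $\eta=\pi\ep^2/6$ and choose an integer $N$ with $N\eta>\pi R^2$. Let $D$ be a round ball of radius $R$ in $A\cong\R^{2n}$. Cutting off a translation gives $\phi\in\Ham^c(M)$ with $\phi^k(D)\cap D=\varnothing$ for $1\leq k\leq N$. Since $\|\phi\|=0$, we have $\phi=\phi_H^1$ with $L(H)<\eta$. After reparametrizing time we may assume that $H$ extends smoothly with period $1$ in $t$. Each $H_t$ vanishes somewhere, so $\int_0^1\max|H_t|\,dt<\eta$. Choose a smooth $h\colon\R/\Z\to\R$ with $h(t)>\max|H_t|+\eta$ and $\int_0^1h\,dt<3\eta$. The annulus
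\[ Z=\{(t,v)\in(\R/\Z)\times\R\mid |v|<h(t)\} \]
has area less than $6\eta$, so it embeds symplectically in $B^2(\ep)$. The map
\begin{gather*} D\times(0,N)\times(0,\eta)\to M\times Z,\\ (p,t,v)\mapsto\big(\phi_H^t(p),\ t\bmod1,\ v-H_t(\phi_H^t(p))\big) \end{gather*}
preserves $\omega+dt\wedge dv$. If $(p,t,v)$ and $(p',t+k,v')$ have the same image, where $0\leq k<N$ is an integer, then $p=\phi^k(p')$. This forces $k=0$, so the map is injective. Finally, $B^{2n+2}(R)\subset B^{2n}(R)\times B^2(R)$ embeds symplectically in its domain.
\end{proof}

\subsection{Outline of the proofs}

If $H\geq0$ is slow and $\psi$ displaces its support, the commutator of $\phi_H^1$ and $\psi$ is generated by the slow function $H-H\circ\psi^{-1}$. This path has length $2\max H$, while the commutator can also be reached at cost roughly $2\|\psi\|$. Comparing the two gives Theorem \ref{tame}.

For Theorem \ref{wild} we move a thin slab $\R^n\times(-\delta,\delta)^n$ in $\R^{2n}$ by rapidly oscillating shears, which cost very little energy. The slab is not displaced in $\R^{2n}$. However, the overlaps between its positions at different times split into two open and closed families, one of which contains the overlaps between nearby times. We glue the positions of the slab together along that family only. In the resulting manifold the initial and final positions are disjoint.

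Section \ref{background} collects the background. Theorems \ref{tame}, \ref{wild} and \ref{ot} are proven in Sections \ref{below}, \ref{above} and \ref{symp}, respectively.

\section{Hofer geometry}\label{background}

The length of a Hamiltonian path is unchanged by pointwise inversion and by conjugation with a fixed symplectomorphism, and it is subadditive under pointwise products. Hence $\|\cdot\|$ is symmetric, conjugation invariant and subadditive. Writing $[f,g]=fgf^{-1}g^{-1}$, we obtain $\|[f,g]\|\leq2\min\{\|f\|,\|g\|\}$.

We quote two results. The first is Schlenk's extension of a theorem of McDuff and Slimowitz \cite{MSl}.

\begin{theorem}[{\cite[Theorem 1.3]{Sch}}]\label{minimal} Let $(M,\omega)$ be tame and strongly semipositive, and let $G\colon M\to\R$ be compactly supported and slow. Then $\{\phi_G^t\}_{0\leq t\leq1}$ minimizes length among the paths in $\Ham^c(M)$ homotopic to it with fixed endpoints.
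\end{theorem}

\begin{theorem}[Banyaga \cite{Ba}]\label{simple} If $(M,\omega)$ is an exact symplectic $2n$-manifold, then the kernel of the Calabi homomorphism
\[ \Cal\colon\Ham^c(M)\to\R,\qquad \Cal(\phi_H^1)=\int_0^1\!\!\int_MH_t\,\omega^n\,dt, \]
is a simple group.
\end{theorem}

The argument for the next lemma is due to Eliashberg and Polterovich \cite{EP}.

\begin{lemma}\label{vanish} Let $(M,\omega)$ be exact and of infinite volume. If $e(U,M)=0$ for some nonempty open set $U$, then $\|\cdot\|$ vanishes on $\Ham^c(M)$.
\end{lemma}

\begin{proof} Choose noncommuting $f,g\in\Ham^c(M)$ supported in a compact set $K\subset U$. If $\psi$ displaces $K$, then $\psi f^{-1}\psi^{-1}$ commutes with $g$. Hence $[f,g]=[[f,\psi],g]$, and $\|[f,g]\|\leq4\|\psi\|$. It follows that $\|[f,g]\|=0$. The normal subgroup $\{\phi\mid\|\phi\|=0\}$ thus meets $\ker\Cal$ nontrivially, and so contains it by Theorem \ref{simple}. Therefore $\|\phi\|$ depends only on $\Cal(\phi)$. Since the volume is infinite, every real number is the integral of a compactly supported function with arbitrarily small uniform norm.
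\end{proof}

\section{Bounding $e$ from below on tame manifolds}\label{below}

The following proposition holds on any symplectic manifold. It applies the commutator estimate of \cite{EP} to paths, and it takes the place of the curve shortening procedure, going back to Sikorav, that is used in \cite{Sch}.

\begin{prop}\label{comm} Let $H\colon M\to\R$ be compactly supported, and suppose that $\psi=\phi_K^1$ displaces $\supp H$. Put $G=H-H\circ\psi^{-1}$. Then $\{\phi_G^s\}_{0\leq s\leq1}$ is homotopic with fixed endpoints to a path of length at most $2L(K)$. If $H$ is slow, then so is $G$.
\end{prop}

\begin{proof} The family $\Gamma(s,t)=[\phi_H^s,\phi_K^t]$, $(s,t)\in[0,1]^2$, equals the identity when $s=0$ or $t=0$. So the paths $s\mapsto\Gamma(s,1)$ and $t\mapsto\Gamma(1,t)$ are homotopic with fixed endpoints. The first is the product of the flows of $H$ and $-H\circ\psi^{-1}$. These functions have disjoint supports, so $\Gamma(s,1)=\phi_G^s$. The second is the product of the paths $\phi_H^1\phi_K^t(\phi_H^1)^{-1}$ and $(\phi_K^t)^{-1}$, each of which has length $L(K)$.

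A nonconstant orbit of $X_G$ is either an orbit of $X_H$ or the image under $\psi$ of a time-reversed orbit of $X_H$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}] Let $H\in\mathcal H(A)$ be slow, and let $\phi_K^1$ displace $\supp H$. The function $G$ of Proposition \ref{comm} has maximum $\max H$ and minimum $-\max H$. By Theorem \ref{minimal},
\[ 2\max H=L(G)\leq2L(K). \]
Taking the infimum over $K$ gives $\max H\leq e(\supp H,M)\leq e(A,M)$.
\end{proof}

\begin{remark} The factor $4$ also disappears from the stable inequality of \cite{Sch}. If $M\times T^*S^1$ is tame and strongly semipositive, then
\[ c_{HZ}^\circ(A,M)\leq e(A\times S^1,M\times T^*S^1). \]
Indeed, let $H\in\mathcal H(A)$ be slow and let $v$ be the fiber coordinate of $T^*S^1$. A map displacing $\supp H\times S^1$ also displaces the support of $H(p)\chi(v)$, where $0\leq\chi\leq1$ is a sufficiently narrow bump function equal to $1$ near $0$. Along an orbit of this function, $v$ is constant, the angle in $S^1$ moves at constant speed, and $p$ follows $\chi(v)X_H$. The function is therefore slow, and the preceding proof applies to it.
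\end{remark}

\section{An open set with zero displacement energy}\label{above}

Give $\R^{2n}$ coordinates $z=(x,y)$ and the form $\omega_0=\sum dx_j\wedge dy_j$, and write $I=[0,1]$. Theorem \ref{wild} is a consequence of the following statement, which is purely differential-topological.

\begin{prop}\label{unfold} Let $n\geq2$. There are $\delta>0$ and smooth functions $g_1,g_2\colon I\times\R\to\R$, each $2\pi$-periodic and of mean zero in its second variable, with the following property. Put $S=\R^n\times(-\delta,\delta)^n$ and
\[ \Phi_t(x,y)=\big(x,\ y_1+g_1(t,e^{x_1}),\ y_2+g_2(t,e^{x_2}),\ y_3,\dots,y_n\big). \]
Then there are a manifold $M$, a local diffeomorphism $\Pi\colon M\to\R^{2n}$, and a smooth family of open embeddings $\sigma_t\colon S\to M$, $t\in I$, such that
\[ \Pi\circ\sigma_t=\Phi_t|_S\qquad\text{and}\qquad\sigma_0(S)\cap\sigma_1(S)=\varnothing. \]
\end{prop}

\begin{proof}[Proof of Theorem \ref{wild}, given Proposition \ref{unfold}]
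Let $\omega=\Pi^*\omega_0$, an exact symplectic form. Each $\Phi_t$ preserves $\omega_0$, so each $\sigma_t$ is symplectic. Put $A=\sigma_0(S)$. If $u\colon(-\delta,\delta)\to\R$ is a diffeomorphism, then the maps $(x_j,y_j)\mapsto(x_j/u'(y_j),u(y_j))$ identify $S$, and hence $A$, symplectically with $\R^{2n}$.

For $R>0$ define functions on $\R^{2n}$ by
\[ F_t(x,y)=-\sum_{j=1}^2\int_R^{x_j}\partial_tg_j(t,e^\xi)\,d\xi. \]
Then $X_{F_t}=\sum_{j=1}^2\partial_tg_j(t,e^{x_j})\,\partial_{y_j}$, so that $\partial_t\Phi_t=X_{F_t}\circ\Phi_t$. As $\Pi$ is a local symplectomorphism,
\begin{equation}\label{velocity} \partial_t\sigma_t=X_{F_t\circ\Pi}\circ\sigma_t. \end{equation}

Because $g_j(t,\cdot)$ has mean zero for every $t$, the functions
\[ k_j(t,\theta)=\int_0^\theta\partial_tg_j(t,\theta')\,d\theta' \]
are periodic in $\theta$. They are therefore bounded by a constant $C$, which does not depend on $R$. Integration by parts gives
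\[ \int_R^{x_j}\partial_tg_j(t,e^\xi)\,d\xi=\Big[e^{-\xi}k_j(t,e^\xi)\Big]_R^{x_j}+\int_R^{x_j}e^{-\xi}k_j(t,e^\xi)\,d\xi, \]
and for $x_j\geq R$ this has absolute value at most $2Ce^{-R}$. Thus
\begin{equation}\label{small} |F_t|\leq4Ce^{-R}\quad\text{on}\quad W=\{x_1>R,\ x_2>R\}. \end{equation}

Now let $K\subset S$ be compact. Translate $K$ in the $x$-directions to a set $K'\subset S\cap W$. Cutting off the Hamiltonian of this translation inside $S$, and transporting it by $\sigma_0$, we obtain $\psi\in\Ham^c(M)$ with $\psi(\sigma_0(K))=\sigma_0(K')$.

The maps $\Phi_t$ do not change $x$, so the compact set $\bigcup_{t\in I}\sigma_t(K')$ lies in $\Pi^{-1}(W)$. Choose a smooth $\chi\colon M\to[0,1]$ which equals $1$ near this set and has compact support in $\Pi^{-1}(W)$. Put $H_t=\chi\cdot(F_t\circ\Pi)$. By \eqref{velocity} we have $\phi_H^t\circ\sigma_0=\sigma_t$ on $K'$. Since $\sigma_1(S)$ misses $\sigma_0(S)$, the map $\phi_H^1$ displaces $\sigma_0(K')$. Hence $\psi^{-1}\phi_H^1\psi$ displaces $\sigma_0(K)$. It is generated by $H_t\circ\psi$, and $|H_t\circ\psi|\leq4Ce^{-R}$ by \eqref{small}.

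As $R$ was arbitrary, every compact subset of $A$ is displaced by compactly supported Hamiltonians of arbitrarily small uniform norm. In particular $e(A,M)=0$. The last assertion of the theorem follows from Lemma \ref{vanish}, since $A$ has infinite volume.
\end{proof}

It remains to prove Proposition \ref{unfold}. Along with $g_1$ and $g_2$ we construct a function $\tau$, which will decide which overlaps are glued.

\begin{lemma}\label{waves} There are $\delta>0$ and smooth functions $g_1,g_2,\tau\colon I\times\R\to\R$, $2\pi$-periodic in the second variable, such that:
\begin{itemize}
\item[(i)] $\int_0^{2\pi}g_j(t,\theta)\,d\theta=0$ for all $t\in I$ and $j=1,2$.
\item[(ii)] $\tau(1,\theta)-\tau(0,\theta)>2\pi$ for all $\theta$.
\item[(iii)] If $|g_1(s,\theta)-g_1(t,\theta)|<2\delta$, then $|\tau(s,\theta)-\tau(t,\theta)|\neq2\pi$.
\item[(iv)] Let $r,s,t\in I$ and $\theta_1,\theta_2\in\R$. Suppose that, for both $j=1$ and $j=2$, the numbers $g_j(r,\theta_j)$, $g_j(s,\theta_j)$, $g_j(t,\theta_j)$ differ pairwise by less than $2\delta$. If
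\[ |\tau(r,\theta_1)-\tau(s,\theta_1)|<2\pi\quad\text{and}\quad|\tau(s,\theta_1)-\tau(t,\theta_1)|<2\pi, \]
then $|\tau(r,\theta_1)-\tau(t,\theta_1)|<2\pi$.
\end{itemize}
\end{lemma}

The formula for $g_1$ is modeled on L\'evy's example \cite{Le} of a function with no horizontal chord of a prescribed length. Adjusting its mean by a reparametrization is a device familiar from Gromov's convex integration.

\begin{proof} Let
\[ \mu(b)=\frac1{2\pi}\int_0^{2\pi}\sin(u+b\cos u)\,du=\frac1{2\pi}\int_0^{2\pi}\cos u\,\sin(b\cos u)\,du. \]
The two integrals agree because $\sin u\cos(b\cos u)$ is odd and periodic. We have $\mu(0)=0$, and
\[ \mu'(b)=\frac1{2\pi}\int_0^{2\pi}\cos^2u\,\cos(b\cos u)\,du>0\qquad\text{for }|b|\leq1. \]
So there is a smooth $b\colon I\to I$ with $\mu(b(t))=t\mu(1)$, and $b(0)=0$. Put $a=8/\mu(1)$ and define
\begin{align*}
\tau(t,\theta)&=8t+b(t)\cos(8t+\theta),\\
g_1(t,\theta)&=\tau(t,\theta)-a\sin\big(\tau(t,\theta)+\theta\big),\\
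g_2(t,\theta)&=\sin(t+\theta).
\end{align*}
The substitution $u=8t+\theta$ shows that the mean of $g_1(t,\cdot)$ is $8t-a\mu(b(t))=0$. The mean of $g_2(t,\cdot)$ is also zero, so (i) holds. Since $\tau(0,\theta)=0$ and $\tau(1,\theta)\geq7$, (ii) holds as well. Next,
\begin{equation}\label{chord} \tau(s,\theta)-\tau(t,\theta)=\pm2\pi\quad\Longrightarrow\quad g_1(s,\theta)-g_1(t,\theta)=\pm2\pi, \end{equation}
which gives (iii) for every $\delta\leq1$.

Suppose that (iv) fails for each $\delta=1/k$, $k=1,2,\dots$. By periodicity and compactness we may pass to a limit of counterexamples. This yields $r,s,t,\theta_1,\theta_2$ with
\[ g_j(r,\theta_j)=g_j(s,\theta_j)=g_j(t,\theta_j)\qquad(j=1,2) \]
and, abbreviating $\tau(\cdot,\theta_1)$ to $\tau(\cdot)$,
\[ |\tau(r)-\tau(s)|\leq2\pi,\qquad|\tau(s)-\tau(t)|\leq2\pi,\qquad|\tau(r)-\tau(t)|\geq2\pi. \]
By \eqref{chord}, all three inequalities are strict. Then $r\neq t$ by the third, $r\neq s$ by the second and third, and $s\neq t$ by the first and third. So $\sin(\cdot+\theta_2)$ takes the same value at three distinct points of $[0,1]$, which is impossible. Hence (iv) holds for some $\delta\leq1$.
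\end{proof}

\begin{proof}[Proof of Proposition \ref{unfold}] Take $\delta,g_1,g_2,\tau$ from Lemma \ref{waves}. For $t\in I$ let $U_t=\Phi_t(S)$, an open subset of $\R^{2n}$, and for $z=(x,y)$ put $\tau_t(z)=\tau(t,e^{x_1})$. If $z\in U_s\cap U_t$ and $j\in\{1,2\}$, then $g_j(s,e^{x_j})$ and $g_j(t,e^{x_j})$ are both at distance less than $\delta$ from $y_j$, so they differ by less than $2\delta$. By (iii), $U_s\cap U_t$ is therefore the disjoint union of the two \emph{open} sets
\begin{align*}
U_{st}&=\{z\in U_s\cap U_t\mid |\tau_s(z)-\tau_t(z)|<2\pi\},\\
V_{st}&=\{z\in U_s\cap U_t\mid |\tau_s(z)-\tau_t(z)|>2\pi\}.
\end{align*}
Clearly $U_{tt}=U_t$ and $U_{st}=U_{ts}$, and (iv) gives $U_{rs}\cap U_{st}\subset U_{rt}$. So the rule
\[ (s,z)\sim(t,z')\iff z=z'\in U_{st} \]
defines an equivalence relation on the topological disjoint union $\coprod_{t\in I}\{t\}\times U_t$. Let $M$ be the quotient space. Let $q_t\colon U_t\to M$ be the natural maps, and let $\Pi\colon M\to\R^{2n}$ be the continuous map with $\Pi(q_t(z))=z$.

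\emph{Charts.} Each $q_t$ is continuous and injective. It is also open, since for open $O\subset U_t$ the set $q_s^{-1}(q_t(O))=O\cap U_{st}$ is open for every $s$. The inverses of the $q_t$ thus form an atlas whose transition maps are identity maps. For this smooth structure $\Pi$ is a local diffeomorphism.

\emph{The Hausdorff property.} Points with different images under $\Pi$ are separated by preimages of open sets. Two distinct points with the same image have the form $q_s(z)$ and $q_t(z)$ with $z\in V_{st}$. They are separated by the disjoint open sets $q_s(V_{st})$ and $q_t(V_{st})$.

\emph{Dependence on $t$.} Fix $t_0\in I$ and $z_0\in U_{t_0}$. The conditions $z\in U_t\cap U_{t_0}$ and $|\tau_t(z)-\tau_{t_0}(z)|<2\pi$ are open in $(t,z)\in I\times\R^{2n}$, and they hold at $(t_0,z_0)$. Consequently
\[ q_t(z)=q_{t_0}(z)\qquad\text{for all $(t,z)$ near $(t_0,z_0)$.} \]
This shows that the charts with rational $t$ cover $M$, so $M$ is second countable. It also shows that $q_t(z)$ is a smooth function of $(t,z)$. Hence $\sigma_t=q_t\circ\Phi_t|_S$ is a smooth family of open embeddings with $\Pi\circ\sigma_t=\Phi_t|_S$. Being a continuous image of $I\times S$, the manifold $M$ is connected.

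Finally, (ii) gives $U_{01}=\varnothing$, which says that $\sigma_0(S)\cap\sigma_1(S)=\varnothing$.
\end{proof}

\begin{remark} The two shears play different roles. The first produces the splitting $U_s\cap U_t=U_{st}\sqcup V_{st}$, which makes $M$ Hausdorff. The second excludes triple overlaps at well separated times, which makes the gluing transitive. The second is the only reason for assuming $n\geq2$.
\end{remark}

\section{Overtwisted symplectizations}\label{symp}

We transplant the example by means of the following $h$-principle.

\begin{theorem}[{\cite[Corollary 1.4]{BEM}}]\label{bem} Let $(Y,\xi)$ be a connected overtwisted contact manifold and $(N,\zeta)$ an open contact manifold of the same dimension. Let $f\colon N\to Y$ be a smooth embedding. Suppose that $df$ is homotopic, through injective bundle homomorphisms covering $f$, to one which maps $\zeta$ to $\xi$ and preserves their conformal symplectic structures. Then $f$ is isotopic to a contact embedding.
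\end{theorem}

Let $Y$ be as in Theorem \ref{ot}, with $\dim Y=2n+1$, and let $M$ be the $2n$-manifold built in Section \ref{above}. Put $\lambda=\Pi^*\sum x_jdy_j$. Then $\beta=dw+\lambda$ is a contact form on $M\times\R$, where $w$ is the coordinate on $\R$.

\begin{lemma}\label{embed} Every relatively compact connected open subset $N\subset M\times\R$ admits a contact embedding into $Y$.
\end{lemma}

\begin{proof} Choose a locally finite partition of unity $\{\rho_t\}$ subordinate to the cover $\{q_t(U_t)\}$ of $M$, and put $h=\sum_t\rho_t\cdot(\tau_t\circ\Pi)$. Suppose that $p\neq p'$ and $\Pi(p)=\Pi(p')=z$. Consider the differences $\tau_s(z)-\tau_t(z)$, where $q_s(z)=p$ and $q_t(z)=p'$. Each has absolute value greater than $2\pi$, and changing the choice of just one of $s$ and $t$ changes it by less than $2\pi$. So they all have the same sign. Since $h(p)-h(p')$ is a convex combination of them, $|h(p)-h(p')|>2\pi$.

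For $c\in[0,1]$ consider the local diffeomorphisms
\[ f_c\colon M\times\R\to\R^{2n+1},\qquad f_c(p,w)=\big(\Pi(p),\ (1-c)(h(p)+\arctan w)+cw\big). \]
By the previous paragraph $f_0$ is injective, hence an open embedding. The map $f_1$ pulls the standard contact form $dw+\sum x_jdy_j$ back to $\beta$. The $f_c$ differ only in their last coordinate, and translations in that coordinate preserve the standard form. Translating the $df_c$ therefore gives a homotopy of fiberwise isomorphisms covering $f_0$, from $df_0$ to one that preserves the contact hyperplanes and their conformal symplectic structures.

The set $f_0(N)$ is bounded, so a contact dilation followed by a Darboux chart embeds it in $Y$. Now apply Theorem \ref{bem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ot}] In the symplectization $((0,\infty)\times M\times\R,d(r\beta))$, fix a closed Darboux ball $B\subset(1,2)\times A\times\R$. Let $\ep>0$. By Section \ref{above}, the projection of $B$ to $A$ is displaced in $M$ by a compactly supported $H$ with $|H|\leq\ep$. The Hamiltonian vector field of $rH_t$ on the symplectization is
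\[ X_{H_t}-\big(H_t+\lambda(X_{H_t})\big)\partial_w. \]
Its flow exists for $t\in I$, preserves $r$ and covers $\phi_H^t$, so it displaces $B$. Cut off $rH_t$ inside $\{r<2\}$, leaving it unchanged near the compact set swept out by $B$. The result displaces $B$ and has length at most $4\ep$. Both $B$ and its support lie in $(0,\infty)\times N$ for some $N$ as in Lemma \ref{embed}.

Let $f\colon N\to Y$ be a contact embedding, with $f^*\alpha=\kappa\beta$. The embedding $(r,\nu)\mapsto(r/|\kappa(\nu)|,f(\nu))$ of $(0,\infty)\times N$ into $SY$ pulls $r\alpha$ back to $\pm r\beta$. The sign is immaterial, because a ball has an antisymplectic involution and displacement energy is unchanged on negating the symplectic form. Thus $SY$ contains closed Darboux balls $B_\ep$, all of the same radius, with $e(B_\ep,SY)\leq4\ep$.

Any two of these balls are related by an element of $\Ham^c(SY)$, by the usual Alexander trick. In detail, let $m_c\colon SY\to SY$ multiply $r$ by $c^{-2}$. If $\varphi$ is a symplectic embedding of a closed ball centered at $0$, then so is $\varphi_c(z)=m_c(\varphi(cz))$ for $0<c\leq1$. Two such embeddings $\varphi,\varphi'$ become symplectically isotopic when restricted to a sufficiently small concentric ball, since $SY$ and the linear symplectic group are connected. Rescaling this isotopy joins $\varphi_c$ to $\varphi'_c$ for small $c$. So $\varphi$ and $\varphi'$ are isotopic through symplectic embeddings. As the ball is compact and simply connected, the isotopy extends to a compactly supported Hamiltonian isotopy of $SY$.

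It follows that $e(B_\ep,SY)$ does not depend on $\ep$, and hence is zero. Since $SY$ is exact and has infinite volume, Lemma \ref{vanish} shows that its Hofer pseudo-norm vanishes. For the last statement, take $Y$ to be $\R^{2m-1}$ with an overtwisted contact structure.
\end{proof}

\end{document}
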